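\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{{\sc Proof. }}{\hfill$\Box$\vspace{0.1in}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cC}{{\cal C}}

\title{An Integrality Gap Bound of $9/8$ for the Traveling Salesman Problem
with Distances One and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the {\em traveling salesman problem with distances one and two} ($(1,2)$-TSP for
short), we seek a cheapest tour in a complete graph whose edges cost 1 or 2. The
integrality gap of the subtour linear program for this problem is at least $\frac{10}{9}$
and is conjectured to equal $\frac{10}{9}$. The best upper bound known so far is
$\frac54$. We lower it to $\frac98$. We also prove the conjectured bound whenever the
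cost-1 edges in the support of some optimal fractional solution contain no 5-cycle, and
the bound is tight for this class. The general conjecture remains open. Both bounds come
from one polynomial-time rounding algorithm, which deforms the fractional solution into a
special path-cycle cover in which certain small vertex sets are required to have degree one.
\end{abstract}

\section{Introduction}\label{sec:intro}
The {\em traveling salesman problem with distances one and two} ($(1,2)$-TSP for short) is
to find a cheapest Hamiltonian cycle in a complete graph in which every edge costs 1 or 2.
It is APX-hard \cite{PY93}. The standard lower bound on the cost of a tour is the value of
the {\em subtour LP}, and the worst ratio of the optimum to this value is the {\em
integrality gap}. A nine-city instance of Williamson \cite{Wil90} shows that the gap for
$(1,2)$-TSP is at least $\frac{10}{9}$. Qian, Schalekamp, Williamson, and van Zuylen
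\cite{QSWZ15} conjectured that this is its exact value.

For every metric, the gap is at most $\frac32$ by a result of Wolsey \cite{Wol80}, which
Karlin, Klein, and Oveis Gharan \cite{KKO22} improved by a tiny constant. For $(1,2)$-TSP,
the work of Qian {\em et al.} \cite{QSWZ15} and of Mnich and M\"omke \cite{MM18} brought
the bound down to $\frac54$. To our knowledge, this is still the best bound that holds for
all instances. The same two papers obtain $\frac76$ or $\frac{10}{9}$ under additional
assumptions on the optimal fractional solution, such as half-integrality or a subcubic
support. Qian {\em et al.} also verified by computer that the gap is at most
$\frac{10}{9}$ on instances with at most 12 cities. If tours are replaced by 2-factors,
the ratio $\frac{10}{9}$ holds for every metric \cite{SWZ14}.

Approximation algorithms for $(1,2)$-TSP have been studied as well. Papadimitriou and
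Yannakakis \cite{PY93} achieved a ratio of $\frac76$ by patching a triangle-free
2-matching computed with Hartvigsen's algorithm \cite{Har84}. Berman and Karpinski
\cite{BK06} later achieved $\frac87$; see also \cite{AMP18}. These guarantees compare the
output with an optimal tour, so they do not bound the integrality gap.

In this paper, we show how to round the subtour LP of an instance with $n\ge9$ cities at
an additive loss of at most $\frac n8$. It follows that the gap is at most $\frac98$. The
loss is at most $\frac n9$ if the cost-1 edges in the support contain no 5-cycle. This
proves the conjecture for such instances, and Williamson's instance is one of them. We do
not prove the conjecture in general. What remains open is the interval from $\frac{10}{9}$
to $\frac98$, which is one tenth as long as before.

The proof rests on three ideas. The first has a parallel in the algorithm of Chen, Harada, and
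Wang \cite{CHW16} for the maximum internal spanning tree problem. They work with a {\em
special} triangle-free path-cycle cover, in which designated vertices have degree at most
one. This restriction excludes harmful short cycles and still leaves a matching problem. We
impose degree one on entire short cycles. In \cite{CHW16}, the restriction is justified by
an exchange in an optimal solution, which is not available for a fractional solution. Our
second idea is therefore to move the fractional solution toward an optimum of the current
matching problem, and to impose a new restriction at the moment when the moving point
satisfies it. The process ends at a half-integral point, each of whose odd cycles costs one
path end. A few kinds of odd cycles have too few vertices to pay for this. Our third idea
is to exclude them in advance by further conditions that the subtour LP implies.

Several ingredients are known. The proof of Lemma~\ref{lem:vertex} is the classical
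half-integrality argument for fractional matchings \cite{Bal65}. Replacing triangles and
4-cycles by matching gadgets is standard in the study of restricted 2-matchings. Exchanges
along odd cycles similar to our Operation~4 are used in \cite{QSWZ15}, and joining cycles
into paths is used in \cite{PY93,BK06,CHW16}.

Section~\ref{sec:def} fixes notation and treats one exceptional case.
Section~\ref{sec:reduce} describes the restrictions and the rules for imposing them.
Section~\ref{sec:prefer} computes the half-integral point, Section~\ref{sec:trans} turns it
into a path cover, and Section~\ref{sec:analysis} counts the paths.

\section{Basic Definitions}\label{sec:def}
Let $V$ be a set of $n$ cities with costs $c_e\in\{1,2\}$ on all pairs. For a vertex set
$X$, let $\delta(X)$ be the set of edges with exactly one endpoint in $X$. For a vector $y$
and an edge set $F$, the {\em mass} of $F$ is $y(F)=\sum_{e\in F}y_e$. The subtour LP
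minimizes $\sum_e c_ex_e$ subject to
\[
x(\delta(v))=2\ \ (v\in V),\qquad
x(\delta(X))\ge2\ \ (\emptyset\ne X\subsetneq V),\qquad 0\le x\le1 .
\]
We write $lp$ for its value and fix an optimal solution $x^*$. Let $G$ be the graph on $V$
formed by the cost-1 edges in the support of $x^*$, and let $d$ be the mass of the cost-2
edges under $x^*$. Then $lp=n+d$.

A {\em path-cycle cover} of $G$ is a spanning subgraph whose components are paths and
cycles. It is a {\em path cover} if it has no cycle. Every path has two {\em ends}; for a
one-vertex path, both are at that vertex. A path cover with $p$ paths extends to a tour of
cost at most $n+p$.

Construct $G^+$ from $G$ by adding a vertex $\omega$ and two parallel edges from $\omega$
to each $v\in V$. Define $x$ on $G^+$ as follows. It agrees with $x^*$ on $G$, and each of
the two new edges at $v$ receives half of the mass of the cost-2 edges at $v$. From now on,
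$\delta$ refers to $G^+$, whereas paths, cycles, and adjacency refer to $G$. We have $0\le
x\le1$ and
\begin{equation}\label{eq:x}
x(\delta(v))=2\ \ (v\in V),\qquad
x(\delta(X))\ge2\ \ (\emptyset\ne X\subsetneq V),\qquad x(\delta(\omega))=2d .
\end{equation}

A {\em $k$-cycle} is a cycle with $k$ vertices. It may have chords, and we often identify
it with its vertex set. Two disjoint vertex sets are {\em adjacent} if an edge of $G$ joins
them. We abbreviate $R\cup\{u\}$ to $R+u$.

A {\em triple} is the union of three disjoint, pairwise adjacent 5-cycles. A {\em hinge} is
a pair $(R,u)$ with $u\in V\setminus R$ that has one of the following forms, where $S$ and
$S'$ are disjoint 5-cycles.
\begin{itemize}
\item[H1.] $R=S\cup S'$, the cycles $S$ and $S'$ are adjacent, and $u$ is adjacent to both.
\item[H2.] $R=S\cup S'\cup\{b,c\}$ with $b,c\notin S\cup S'$, the vertex $b$ is adjacent to
  $S$, the vertex $c$ is adjacent to $S'$, and $ubc$ is a 3-cycle.
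\end{itemize}
For a hinge, $N(R,u)$ denotes the set of edges in $\delta(R)$ that are not incident to $u$.

\begin{lemma}\label{lem:hinge}
For every hinge $(R,u)$, the following statements hold.
\begin{enumerate}
\item Both $G[R]$ and $G[R+u]$ have Hamiltonian paths.
\item For each $v\in R$, the set $R+u$ can be partitioned into a path starting at $v$ and a
  path of at least two vertices starting at $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
A cycle has a Hamiltonian path starting at any of its vertices. So it can be placed at
either end of a path, and we denote such a piece by the name of the cycle.

For H1, the Hamiltonian paths are $SS'$ and $SuS'$. For $v\in S$, take $S$ and $uS'$.
For H2, the Hamiltonian paths are $SbcS'$ and $SbucS'$. For $v\in S$, take $S$ and $ubcS'$;
for $v=b$, take $bS$ and $ucS'$. The remaining choices of $v$ are symmetric.
\end{proof}

The algorithm needs every triple to be a proper subset of $V$. The next lemma disposes of
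the other case.

\begin{lemma}\label{lem:15}
If $V$ is a triple, then $G$ has a path cover with at most $\frac n8+d$ paths.
\end{lemma}
\begin{proof}
Here $n=15$, and two paths always suffice. So assume that $d<\frac18$ and, for a
contradiction, that $G$ has no Hamiltonian path. By (\ref{eq:x}), each of the three cycles
sends mass more than $\frac74$ to the other two together. Hence at most one pair of cycles
is joined by mass at most $\frac78$, and some cycle $S$ sends more than $\frac78$ to each
of the others. Let $A$ and $B$ be the sets of vertices of $S$ adjacent to these two cycles,
respectively. No Hamiltonian path of $G[S]$ runs from $A$ to $B$. In particular, no edge of
the cycle $S$ joins $A$ to $B$.

If $A\cup B=\{a\}$, then $x(\delta(S\setminus\{a\}))<\frac14+2d<2$, contrary to
(\ref{eq:x}). So we can write $S=v_1v_2v_3v_4v_5$ with $v_1\in A$ and $v_3\in B$. Then
$v_2\notin A\cup B$, $v_4\notin A$, and $v_5\notin B$. We cannot have both $v_4\in B$ and
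$v_5\in A$, so by symmetry we assume $v_4\notin B$. Neither $v_2v_4$ nor $v_2v_5$ is an
edge, since these would give the paths $v_1v_5v_4v_2v_3$ and $v_1v_2v_5v_4v_3$.

If $v_5\notin A$, then all edges of $G$ at $v_2$, $v_4$, and $v_5$ lie inside $S$. Their
mass is at least $6-1-2d>4$, which contradicts $x(\delta(S))\ge2$. Thus $v_5\in A$, and so
$B=\{v_3\}$. Moreover, $v_1v_4$ is not an edge, since it would give the path
$v_5v_4v_1v_2v_3$. Now $v_2$ and $v_4$ have degree two in $G$, so the edges $v_2v_3$ and
$v_3v_4$ have total mass at least $2-2d$. Hence $v_3$ sends less than $\frac14$ out of $S$,
although it has to send more than $\frac78$.
\end{proof}

Until Theorem~\ref{th:main}, we assume that $n\ge9$ and that $V$ is not a triple.

\section{Reduction Rules}\label{sec:reduce}
\subsection{Parts}
The algorithm maintains a partition $\cP$ of $V$. Each {\em part} $X$ is declared to be of
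one of three kinds. The number $k(X)$ given below will be the number of path ends that $X$
contributes by itself.

\begin{description}
\item[Link.] $X$ is a single vertex, a 3-cycle, or a 4-cycle, and $k(X)=0$. The set
  $\delta(X)$ is divided into {\em classes}. If $|X|=1$, each edge is a class. Otherwise,
  the edges at each vertex of $X$ form a class, with one exception: if two opposite
  vertices of a 4-cycle $X$ are not adjacent, then the edges at the {\em other} two
  vertices together form one class.
\item[Tail.] $X$ is a cycle with 5 to 8 vertices and $k(X)=1$, or $X$ is a triple and
  $k(X)=3$.
\item[Coupler.] $X$ is $R$ or $R+u$ for a specified hinge $(R,u)$, and $k(X)=2$. Its two
  {\em sides} are $N(R,u)$ and $\delta(X)\setminus N(R,u)$. We create one {\em dummy edge}
  for $X$ and add it to both sides.
\end{description}

Two edges from different classes of a link $X$ meet $X$ at the two ends of a Hamiltonian
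path of $G[X]$. This is clear except for opposite vertices $v_1$ and $v_3$ of a 4-cycle
$v_1v_2v_3v_4$. In that case $v_2v_4$ is an edge, and $v_1v_2v_4v_3$ is such a path.

We associate a polytope $Q(\cP)$ with $\cP$. It has a nonnegative variable for each dummy
edge and for each edge of $G^+$ that is not inside a part. Its constraints are as follows.
\begin{itemize}
\item For each link $X$, the mass of $\delta(X)$ is 2 and each class has mass at most 1.
\item For each tail $X$, the mass of $\delta(X)$ is 1.
\item Each side of each coupler has mass 1, counting the dummy edge.
\end{itemize}
All coordinates of a point of $Q(\cP)$ lie in $[0,1]$. We call $y\in Q(\cP)$ {\em feasible}
if $y(\delta(\omega))\le2d$ and the following conditions hold.

\begin{itemize}
\item[C1.] If $X$ is a 3-cycle or a 4-cycle and is a union of at least two parts, then
  $y(\delta(X))\ge2$.
\item[C2.] If $X$ is a triple or a cycle with 5 to 8 vertices and is a union of at least
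  two parts, then $y(\delta(X))\ge1$.
\item[C3.] Let $(R,u)$ be a hinge such that $u$ lies in a link and $R$ is not a part. If
  $X\in\{R,R+u\}$ is a union of parts and $m=y(\delta(X)\setminus N(R,u))$, then
  \[ y(N(R,u))\ge\min\{m,\,2-m\}. \]
\end{itemize}

In C3, both choices of $X$ are possible only if $\{u\}$ is a part. The two values of $m$
then add up to 2 and give the same inequality. Note that C3 is not a convex condition. We
will only need that both of its sides are continuous in $y$.

\begin{lemma}\label{lem:start}
If every part is a single vertex, then $x$ is feasible.
\end{lemma}
\begin{proof}
The sets in C1 and C2 are proper subsets of $V$, so (\ref{eq:x}) gives everything except
C3. For C3, take $X=R$. Then $x(N(R,u))=x(\delta(R))-m\ge2-m$.
\end{proof}

\subsection{Merging Parts}
Let $y$ be feasible. Each of the following operations merges the parts inside a set $X$ and
discards the variables that no longer exist. An operation is {\em safe} if it decreases the
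number of parts and keeps $y$ feasible.

\begin{description}
\item[Operation 1.] If C1 holds with equality for $X$, then make $X$ a link.
\item[Operation 2.] If C2 holds with equality for $X$, then make $X$ a tail.
\item[Operation 3.] If C3 holds with equality for $(R,u)$, then choose $X$ in C3 with
  $m\le1$, make $X$ a coupler for this hinge, and give its dummy edge the value $1-m$.
\end{description}

\begin{lemma}\label{lem:safe}
Operations 1 through 3 are well defined and safe.
\end{lemma}
\begin{proof}
In each case $X$ contains at least two parts. The constraints of the other parts and the
mass of $\delta(\omega)$ are unchanged. A union of new parts is a union of old parts, and a
new link consists of old links. So each inequality that C1--C3 require afterward was
already required before. It remains to verify the constraints of $Q(\cP)$ for $X$. This is
immediate for Operation~2.

{\em Operation 1:} We must show that each class has mass at most 1. Suppose first that $X$
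consists of a three-vertex link and a single vertex. The mass between them is 1, so each of
them sends mass 1 out of $X$. The edges of any one class all start in the same one of these
two parts, and the claim follows.

Otherwise, all parts in $X$ are single vertices, and the mass inside $X$ is $|X|-1$. If $X$
is a 3-cycle, then the mass leaving $X$ at a vertex equals the value of the opposite edge,
which is at most 1. Let $X=v_1v_2v_3v_4$. If $v_2v_4$ is not an edge, then every edge
inside $X$ meets $\{v_1,v_3\}$, so the mass leaving $X$ at these two vertices is at most
$4-3=1$. If $v_2v_4$ is an edge, then C1 shows that the mass inside the 3-cycle $v_2v_3v_4$
is at most 2. So $v_1$ has mass at least 1 inside $X$ and at most 1 outside. The other
classes are symmetric.

{\em Operation 3:} If $\{u\}$ is a part, then one of the two values of $m$ is at most 1.
Otherwise, the edges counted by $m$ all leave the link of $u$ at the vertex $u$. They lie
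in one class, so again $m\le1$. Equality in C3 now reads $y(N(R,u))=m$, and hence both
sides of the new coupler have mass 1.
\end{proof}

\section{Computing a Preferred Point}\label{sec:prefer}
Let $z$ be an extreme point of $Q(\cP)$. We define the {\em sockets} of each part. A tail
$X$ has the single socket $\delta(X)$, and the sockets of a coupler are its sides. For a
link, each class of mass 1 is a socket, and so is the union of the remaining classes if its
mass is positive. An edge is {\em fractional} if its value lies strictly between 0 and 1,
and a socket is {\em fractional} if it contains such an edge.

\begin{lemma}\label{lem:vertex}
The following statements hold.
\begin{enumerate}
\item Every socket has mass 1, and every link has exactly two sockets, at least one of
  which is a single class.
\item Every fractional edge has value $\frac12$ and is not incident to $\omega$.
\item Viewed as edges between sockets, the fractional edges form disjoint odd cycles of
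  length at least 3.
\end{enumerate}
\end{lemma}
\begin{proof}
Let there be $f$ fractional edges and $g$ fractional sockets. Each socket has integral
mass, so a fractional socket contains at least two fractional edges. Each edge lies in at
most two sockets. Hence $f\ge g$.

Any sufficiently small change of the fractional values that preserves the masses of the
sockets stays in $Q(\cP)$. Since $z$ is extreme, the incidence vectors of the fractional
edges with the sockets are linearly independent. Hence $f\le g$.

Thus each fractional socket contains exactly two fractional edges, and each fractional edge
lies in exactly two sockets. These edges form disjoint cycles, which are odd by linear
independence. A socket of mass 2 would consist of classes of mass less than 1 and would
contain at least three fractional edges. So all sockets have mass 1, and the values on each
odd cycle are $\frac12$.
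\end{proof}

We call these odd cycles {\em rings}, to distinguish them from cycles of $G$. A {\em ring
vertex} is a one-vertex link with a fractional socket. It has two edges of value $\frac12$
and one edge of value~1, which we call its {\em stem}.

List the edges of a ring in order, starting and ending at a socket $\sigma$. To {\em raise}
the ring at $\sigma$ is to give them the values $1,0,1,\ldots,1$. To {\em lower} it at
$\sigma$ is to give them the values $0,1,0,\ldots,0$. The mass of $\sigma$ becomes 2 or 0,
respectively, and every other socket keeps mass 1.

\begin{description}
\item[Operation 4.] Suppose that two ring vertices have the same stem $e$. If they are on
  different rings, then set $z_e=0$ and raise the two rings at these vertices. If they are
  on the same ring, then set $z_e=\frac12$ and give the values $1,0,\ldots,1$ to the arc
  between them that has an odd number of edges.
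\item[Operation 5.] If the two sockets of a coupler are on different rings, then set its
  dummy edge to 1 and lower the two rings at these sockets.
\item[Operation 6.] Suppose that one socket $\sigma$ of a coupler is on a ring, and that
  its other socket contains the stem $e$ of a ring vertex $v$ on a different ring. Then
  set the dummy edge to~1, set $z_e=0$, lower the first ring at $\sigma$, and raise the
  second at $v$.
\end{description}

An extreme point $z$ of $Q(\cP)$ is {\em preferred} if it minimizes $z(\delta(\omega))$
over $Q(\cP)$ and none of Operations 4 through 6 applies to it.

\begin{lemma}\label{lem:prefer}
If $Q(\cP)$ is nonempty, then a preferred point can be computed in polynomial time. In a
preferred point, no stem is incident to $\omega$.
\end{lemma}
\begin{proof}
After any of the three operations, each ring vertex named in it still has mass 2, with all
values at most 1. Every other socket has mass 1. Since the sockets of a link are unions of
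classes, the new point lies in $Q(\cP)$. It has the same mass on $\delta(\omega)$.

The new point also has fewer fractional edges. This needs checking only in the second case
of Operation~4. There the arc has at least three edges, because $G$ has no edge parallel to
$e$.

So we start from an optimal extreme point and apply an operation whenever possible. After
each one, we pass to an optimal extreme point of the face obtained by fixing all integral
coordinates. The number of fractional edges decreases each time.

Finally, suppose that a stem joins $v$ to $\omega$. Setting it to 0 and raising the ring at
$v$ gives a point of $Q(\cP)$ with less mass on $\delta(\omega)$, a contradiction.
\end{proof}

The algorithm is as follows.
\begin{enumerate}
\item Let $\cP$ consist of single vertices, and let $y=x$.
\item\label{step:z} Compute a preferred point $z$ of $Q(\cP)$.
\item If $z$ satisfies every inequality in C1--C3 strictly, then go to
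  Step~\ref{step:trans}.
\item\label{step:move} Move $y$ along the segment toward $z$, stopping at the first point
  (possibly $y$ itself) at which an inequality in C1--C3 holds with equality. Perform the
  corresponding one of Operations 1 through 3, and return to Step~\ref{step:z}.
\item\label{step:trans} Transform $z$ into a path cover of $G$ as in
  Section~\ref{sec:trans}, and extend it to a tour.
\end{enumerate}

\begin{lemma}\label{lem:loop}
Step~\ref{step:trans} is reached after fewer than $n$ executions of Step~\ref{step:move}.
At that time, $z$ is preferred, $z(\delta(\omega))\le2d$, and $z$ satisfies C1--C3
strictly.
\end{lemma}
\begin{proof}
We claim that $y$ is feasible whenever Step~\ref{step:z} starts. Initially this is
Lemma~\ref{lem:start}. If $y$ is feasible, then $z$ exists and $z(\delta(\omega))\le
y(\delta(\omega))\le2d$. So the whole segment lies in $Q(\cP)$ and obeys this bound. In
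Step~\ref{step:move}, the smallest slack in C1--C3 is continuous on the segment,
nonnegative at $y$, and nonpositive at $z$. Its first zero therefore exists and is
feasible. By Lemma~\ref{lem:safe}, the operation preserves feasibility and decreases the
number of parts.
\end{proof}

\section{Transforming $z$ into a Path Cover}\label{sec:trans}
From here on, $\cP$ and $z$ are as in Step~\ref{step:trans}. The transformation has three
stages.

In the first stage, we {\em select} all edges of value 1. In each ring, we declare one
socket {\em exposed} and select the ring edges that match the other sockets in consecutive
pairs. The unselected fractional edges are {\em spare}. Every socket that is not exposed
contains exactly one selected edge. A {\em circuit} is a cycle in the multigraph formed by
the links and the selected edges between them. We repeat the following operation as long as
it applies.

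\begin{description}
\item[Operation 7.] Suppose that $\sigma_0,\sigma_1,\sigma_2$ are consecutive on a ring,
  $\sigma_0$ is exposed, and the selected edge $\sigma_1\sigma_2$ lies on a circuit. Then
  select $\sigma_0\sigma_1$ instead of $\sigma_1\sigma_2$, so that $\sigma_2$ becomes the
  exposed socket.
\end{description}

\begin{lemma}\label{lem:op7}
Operation 7 decreases the number of circuits.
\end{lemma}
\begin{proof}
The circuit through $\sigma_1\sigma_2$ is destroyed. It did not contain the part of
$\sigma_0$, because $\sigma_0$ was exposed. A new circuit would have to use
$\sigma_0\sigma_1$. But if we follow the selected edges onward from the link of $\sigma_1$,
we traverse the old circuit and stop at the exposed socket $\sigma_2$.
\end{proof}

In the second stage, we build a path-cycle cover $\cC$. The {\em port edge} of a socket is
its selected edge. For an exposed socket, it is one of its fractional edges that is not a
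dummy edge. We cover each part $X$ by paths as follows.
\begin{itemize}
\item If $X$ is a link, its two port edges are in different classes. Take a Hamiltonian
  path of $G[X]$ between their endpoints.
\item If $X$ is a tail, let $v$ be the endpoint of its port edge. Cover the cycle
  containing $v$ by a path starting at $v$. If $X$ is a triple, cover its other two cycles
  by a second path.
\item If $X$ is a coupler whose dummy edge is selected, take a Hamiltonian path of $G[X]$
  from Lemma~\ref{lem:hinge}.
\item If $X$ is any other coupler, with hinge $(R,u)$, let $v\in R$ be the endpoint of the
  port edge in $N(R,u)$. Take the two paths of Lemma~\ref{lem:hinge} for $v$. If $X=R$,
  delete $u$ from the second path and {\em reroute} the other port edge, which is incident
  to $u$, so that it joins $u$ to the new first vertex of that path.
\end{itemize}
Rerouting does not change the endpoint of the edge outside $X$. Moreover, no edge is
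rerouted by two couplers. Otherwise the hinge vertex of each would lie in the other,
whereas the hinge vertex of the younger coupler lay in a link when that coupler was formed.

Let $\cC$ consist of all these paths and all selected edges that belong to $G$. Let $\rho$
be the number of rings.

\begin{lemma}\label{lem:cover}
$\cC$ is a path-cycle cover of $G$. Its cycles correspond exactly to the circuits, and its
paths have $z(\delta(\omega))+\rho+\sum_{X\in\cP}k(X)$ ends in total.
\end{lemma}
\begin{proof}
Inside a part $X$, the port edges other than dummy edges are attached to distinct path
ends, and exactly $k(X)$ ends have no port edge. Every path inside a tail or coupler has an
end of the latter kind. So cycles pass through links only. A port edge is missing from
$\cC$ exactly when it leads to $\omega$ or its socket is exposed. By
Lemma~\ref{lem:vertex}, this happens $z(\delta(\omega))+\rho$ times.
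\end{proof}

In the third stage, we form a graph $\Gamma$ whose vertices are the cycles of $\cC$. Two of
them are neighbors if a spare edge joins them. We compute a maximum matching in $\Gamma$.
Each matched pair becomes one path, by adding a spare edge between the two cycles and
deleting an incident edge from each. Each unmatched cycle becomes a path by deleting one
edge. Let $\mu$ be the number of paths created in this stage. The result is a path cover
whose number $p$ of paths satisfies
\begin{equation}\label{eq:p}
2p\le 2d+\rho+2\mu+\sum_{X\in\cP}k(X).
\end{equation}

\section{Performance Analysis}\label{sec:analysis}
Let $\lambda=\frac92$ if $G$ has no 5-cycle, and $\lambda=4$ otherwise. In the first case
there are no triples and no couplers, and every tail has at least six vertices. Give each
part $X$ a {\em credit} of $|X|-\lambda k(X)$. We will show that the total credit is at
least $\lambda(\rho+2\mu)$.

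First, each ring vertex takes $\frac12$ from the part at the other endpoint of its stem.
This part exists by Lemma~\ref{lem:prefer}. It is not a ring vertex, because Operation~4
does not apply. Next, each part that has fractional sockets divides its credit equally
among them.

\begin{lemma}\label{lem:credit}
No credit is negative. For a fractional socket $\sigma$ of a part $X$, the following
statements hold.
\begin{enumerate}
\item If $X$ is a link, then $\sigma$ has credit at least $\frac32$, and at least 2 if
  $|X|=4$.
\item If $X$ is a tail and $\lambda=\frac92$, then $\sigma$ has credit at least $\frac32$.
  If $X$ is a tail and $\lambda=4$, then $\sigma$ has credit 1 if $|X|=5$, and at least 2
  otherwise.
\item If $X$ is a coupler with two fractional sockets, then both are on the same ring and
  have credit $\frac12(|X|-8)\ge1$.
\item If $X$ is a coupler with one fractional socket, then $\sigma$ has credit at least
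  $\frac32$, and at least~2 unless its ring contains a ring vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
A part loses at most $\frac12$ for each of its sockets that is not fractional. A ring
vertex loses nothing and ends with $\frac32$. The initial credit of a link is $|X|$, that
of a tail is at least 1, and that of a coupler is $|X|-8\ge2$. This gives nonnegativity and
Statements 1 and~2. Statement~3 follows because Operation~5 does not apply. In Statement~4,
the coupler loses at most $\frac12$. Since Operation~6 does not apply, it can lose this
only to a ring vertex on the ring of $\sigma$.
\end{proof}

The next lemma is the reason for introducing triples and hinges.

\begin{lemma}\label{lem:three}
The sockets of a ring of length 3 have total credit at least $\lambda$.
\end{lemma}
\begin{proof}
For $\lambda=\frac92$, each of them has credit at least $\frac32$. So let $\lambda=4$, and
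assume that the total is less than 4. By Lemma~\ref{lem:credit}, at least two of the
sockets have credit exactly 1. Such a socket belongs to a five-vertex tail, or to a
ten-vertex coupler with both sockets on the ring.

If the ring contains both sockets of such a coupler, let $R$ be that coupler. Otherwise,
let $R$ be the union of two five-vertex tails on the ring. In both cases, $R=S\cup S'$ for
two adjacent 5-cycles. Let $\sigma$ be the third socket and $X$ its part. Exactly two edges
of positive value leave $R$, and both lie in $\sigma$. Let $b$ and $c$ be their endpoints
in $X$.

We can choose the names so that $b$ is adjacent to $S$ and $c$ to $S'$. This is clear for
two tails. For a coupler, the two edges are in different sides. So exactly one of them ends
at the hinge vertex, which is adjacent to both cycles. In particular, $b\ne c$ in this
case.

The credit of $\sigma$ is less than 2. By Lemma~\ref{lem:credit}, $X$ is a five-vertex tail
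or a link with at most three vertices. We distinguish three cases.

{\em Case 1:} $X$ is a tail. Then $R\cup X$ is a triple and $z(\delta(R\cup X))=0$,
contrary to C2.

{\em Case 2:} $X$ is a link and $b=c$. Then $R$ consists of two tails, and $(R,b)$ is a
hinge of form H1. We have $z(N(R,b))=0$ and $m=1$, contrary to C3.

{\em Case 3:} $X$ is a link and $b\ne c$. Then $X$ is a 3-cycle $abc$. As $\sigma$ contains
the classes at $b$ and $c$, the other socket of $X$ is the class at $a$. Put
$R'=R\cup\{b,c\}$. Then $(R',a)$ is a hinge of form H2, the set $R'$ is not a part, and
$R'+a$ is a union of parts. We have $z(N(R',a))=0$ and $m=1$, contrary to C3.
\end{proof}

Write $|C|$ for the number of vertices of a cycle $C$ of $\cC$, and call $C$ {\em short} if
$|C|\le8$.

\begin{lemma}\label{lem:cycle}
For each cycle $C$ of $\cC$, the following statements hold.
\begin{enumerate}
\item The links on $C$ and their sockets have total credit $|C|$.
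\item At most $\frac23|C|$ spare edges leave $C$.
\item If $C$ is short, then $|C|\ge6$ and exactly four spare edges leave $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Credit has moved between parts only along edges of value 1, and no such edge leaves $C$.
This proves Statement~1. Each fractional socket on $C$ contains one spare edge and has
credit at least $\frac32$. This proves Statement~2.

The vertex set of $C$ is a union of at least two links. If $C$ is short, then C1 or C2
applies to it and holds strictly, so $z(\delta(C))>1$. The edges of positive value in
$\delta(C)$ are exactly the spare edges leaving $C$. Their number is even, because every
ring leaves the sockets of $C$ as often as it enters them. So there are at least four.
Statement~2 now gives $|C|\ge6$ and shows that there are fewer than six.
\end{proof}

\begin{lemma}\label{lem:count}
$p\le \dfrac{n}{2\lambda}+d$.
\end{lemma}
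\begin{proof}
Each unmatched cycle and each matched pair of cycles collects the credit of its links and
their sockets. Let $\tau=\frac12(\lambda-3)$, which is $\frac12$ or $\frac34$. Each
unmatched short cycle then receives $\tau$ along each of the four spare edges leaving it.
If the socket at the other end is not on a cycle, that socket pays. Otherwise, it is on a
matched cycle by the maximality of the matching, and the matched pair pays. A socket pays
at most once and had credit at least 1, so its credit stays nonnegative. We now check the
final credits.

{\em Unmatched cycles.} A short one has at least $6+4\tau=2\lambda$. Any other has at least
$9\ge2\lambda$.

{\em Matched pairs.} Let $C$ and $C'$ be matched, with $|C|\ge|C'|\ge6$. Suppose that both
have unmatched neighbors in $\Gamma$. Since there is no augmenting path, they have only one
such neighbor altogether. The pair then makes at most $4\le\frac23|C|$ payments. Otherwise
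only one of the two cycles is involved in payments, and Lemma~\ref{lem:cycle} again bounds
their number by $\frac23|C|$. Since $\tau\le\frac34$, the pair keeps at least
$\frac12|C|+|C'|\ge9\ge2\lambda$.

{\em Rings.} Let $\sigma_{-2},\ldots,\sigma_2$ be consecutive on a ring, where $\sigma_0$
is exposed. Since Operation~7 does not apply, none of these sockets is on a cycle. The
spare edges at $\sigma_{-1}$, $\sigma_0$, and $\sigma_1$ stay among these three sockets, so
they pay nothing. If the ring has length 3, they keep at least $\lambda$ by
Lemma~\ref{lem:three}. Otherwise the five sockets are distinct. They keep at least
$5-2\tau=4$ if $\lambda=4$, and at least $\frac{15}{2}-2\tau=6$ if $\lambda=\frac92$.

The credits counted in these three cases are disjoint, and all other credits are
nonnegative. Hence
\[ n-\lambda\sum_{X\in\cP}k(X)\ \ge\ \lambda(\rho+2\mu). \]
Together with (\ref{eq:p}), this proves the lemma.
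\end{proof}

\begin{theorem}\label{th:main}
For every instance of $(1,2)$-TSP with $n\ge9$ cities, a tour of cost at most $lp+\frac n8$
can be computed in polynomial time. If $G$ has no 5-cycle, then the tour costs at most
$lp+\frac n9$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:count}, or by Lemma~\ref{lem:15} and exhaustive search if $V$ is a
triple, we obtain a tour of cost at most $n+p\le n+d+\frac{n}{2\lambda}=lp+\frac{n}{2\lambda}$.

It remains to bound the running time. Each inequality in C1--C3 is specified by at most 15
vertices, so there are polynomially many. Each has at most two linear pieces with small
integer coefficients, and $z$ is half-integral. Hence, if $y$ is written with a common
denominator, Step~\ref{step:move} lengthens its numbers by only $O(\log n)$ bits.
Lemmas~\ref{lem:prefer}, \ref{lem:loop}, and \ref{lem:op7} bound the remaining work.
\end{proof}

\begin{corollary}
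The integrality gap of the subtour LP for $(1,2)$-TSP is at most $\frac98$. It is exactly
$\frac{10}{9}$ on the instances that have an optimal LP solution whose support contains no
5-cycle of cost-1 edges.
\end{corollary}
\begin{proof}
For $n\ge9$, both upper bounds follow from Theorem~\ref{th:main} and $lp\ge n$. For
$n\le8$, we use the result of Qian {\em et al.} \cite{QSWZ15} that the gap is at most
$\frac{10}{9}$ on all instances with at most 12 cities.

In Williamson's instance \cite{Wil90}, the cost-1 edges form two triangles $a_1a_2a_3$ and
$b_1b_2b_3$ and three paths $a_im_ib_i$. This graph has no 5-cycle. Value $\frac12$ on the
triangles and value 1 on the paths show that $lp=9$. A Hamiltonian cycle in the graph would
contain all three paths and so would cross the cut around a triangle exactly three times,
which is impossible. Thus every tour costs at least 10.
\end{proof}

The analysis does not allow $\lambda>4$ in general. A ring formed by a five-vertex tail and
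two ring vertices accounts for two path ends but is guaranteed only eight vertices. A proof
of the full conjecture along these lines would have to exclude such rings or find
additional credit for them.

\end{document}
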